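\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\inn}{\operatorname{in}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\rdiv}{\mathcal{R}}

\title{Maintaining Strongly Connected Components\\ of Planar Digraphs in Square-Root Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the strongly connected components (SCCs) of a planar digraph that undergoes arbitrary planarity-preserving edge insertions and deletions. We give a deterministic data structure with $\Ot(\sqrt n)$ amortized update time, and another one with $\Ot(n^{2/3})$ worst-case update time. Both maintain the number of SCCs and the size of the largest one. Both find the SCC of a query vertex in $O(\log^2 n)$ time and list it in constant time per vertex. The previous bound, due to Karczmarz and Smulewicz, was $\Ot(n^{6/7})$ in the worst case.

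The $\Ot(\sqrt n)$ bound also holds for reachability queries and for counting the vertices reachable from a query source. Even for reachability, it was known only for updates that respect an embedding, or offline. In the general setting the best bound was $O(n^{0.664})$, amortized and randomized.
\end{abstract}

\section{Introduction}

A strongly connected component (SCC) of a digraph is a maximal set of mutually reachable vertices. The SCCs of a static graph can be found in linear time. In a \emph{fully dynamic} graph, where edges are both inserted and deleted, one update may change the SCCs of all $n$ vertices. A sublinear update time is therefore possible only if the components are represented implicitly.

An implicit representation should do more than tell whether two vertices are strongly connected. One also wants to know how many SCCs there are, how large they are, and which vertices they contain. We call maintaining this global information the \emph{dynamic SCCs} problem.

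\subsection{Previous work}

In general digraphs, SCCs can be maintained in almost linear total time under deletions only~\cite{BPW19} or insertions only~\cite{CKL24}. The fully dynamic problem can be solved in $O(n^{1.529})$ time per update~\cite{KS23}. For sparse digraphs, SETH excludes $O(n^{1-\epsilon})$ update time even for deciding whether there are more than two SCCs~\cite{AW14}.

\paragraph{Planar graphs.}
Subramanian~\cite{Sub93} showed that reachability, and hence pairwise strong connectivity, can be maintained in $\Ot(n^{2/3})$ time per operation as long as the graph stays planar. Diks and Sankowski~\cite{DS07} obtained $\Ot(\sqrt n)$ time when insertions respect an embedding. Without this restriction, the exponent $2/3$ was improved only recently. Karczmarz and W{\l}odarczyk~\cite{KW26} gave a Monte Carlo data structure with $O(n^{0.664})$ amortized update time and the same query time. They also gave an offline algorithm spending $\Ot(n^{0.49})$ time per operation. Under deletions only, the SCCs of a planar digraph can be maintained explicitly in $\Ot(n)$ total time~\cite{IKLS17}.

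Charalampopoulos and Karczmarz~\cite{CK22} supported SCC identifier queries in $O(\log^2 n)$ time with $\Ot(n^{4/5})$ update time. The first sublinear bound for dynamic SCCs, and the best one we know of, is the $\Ot(n^{6/7})$ worst-case bound of Karczmarz and Smulewicz~\cite{KS24}. They also maintain whether the graph is strongly connected in $\Ot(n^{2/3})$ time, and count the vertices reachable from a query source (\emph{dynamic \#SSR}) in $\Ot(n^{4/5})$ time.

\subsection{Our results}

We show that dynamic SCCs with arbitrary planarity-preserving updates can be solved within the bound previously known for reachability with embedding-respecting updates.

\begin{theorem}\label{t:main}
Let $G$ be an $n$-vertex planar digraph undergoing edge insertions and deletions that keep it planar. Consider the following tasks:
\begin{itemize}[itemsep=0pt]
\item maintain the number of SCCs of $G$ and the size of the largest SCC;
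\item given a vertex $v$, return in $O(\log^2 n)$ worst-case time the size of the SCC of $v$ and an iterator that lists this SCC in $O(1)$ worst-case time per vertex.
\end{itemize}
For each of the following bounds there is a deterministic data structure performing both tasks.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item $\Ot(\sqrt n)$ amortized update time: starting from the edgeless graph, $t$ updates take $\Ot(n+t\sqrt n)$ time.
\item $\Ot(n^{2/3})$ worst-case update time, after $\Ot(n)$ preprocessing of any initial graph.
\end{enumerate}
\end{theorem}

Part (b) improves the main theorem of~\cite{KS24} with all its guarantees unchanged. Part (a) is polynomially faster than all previous online data structures for this update model, including those that answer only pairwise queries.

We do not obtain $\Ot(\sqrt n)$ in the worst case, and we do not claim that the exponent $1/2$ is optimal. Going below it online is open already for reachability~\cite{KW26}. The polylogarithmic factors in our update bounds are large, and we do not optimize them.

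\paragraph{Related problems.}
The same tools improve the online reachability bound of~\cite{KW26} and the \#SSR bound of~\cite{KS24}.

\begin{theorem}\label{t:ssr}
In the setting of Theorem~\ref{t:main}, reachability queries and \#SSR queries can be supported deterministically with $\Ot(\sqrt n)$ amortized update time and $\Ot(\sqrt n)$ query time. Alternatively, they can be supported with $\Ot(n^{2/3})$ worst-case update and query time.
\end{theorem}

\paragraph{Organization.}
Section~\ref{s:prelim} collects known tools. In Section~\ref{s:worst} we state a new data structure for the \emph{path nets} of~\cite{KS24} and, as a warm-up, derive Theorem~\ref{t:main}(b). In Section~\ref{s:sccs} we state a data structure for reachability from a set of terminals and derive Theorem~\ref{t:main}(a). These two data structures are constructed in Sections~\ref{s:net} and~\ref{s:reach}. Section~\ref{s:ssr} proves Theorem~\ref{t:ssr}.

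\section{Preliminaries}\label{s:prelim}

From now on we call directed edges \emph{arcs} and reserve the word \emph{edge} for undirected graphs. Digraphs have no loops or parallel arcs, so an edge of the underlying graph carries at most two arcs. We often add auxiliary edges that carry no arc. Paths in digraphs are directed and may consist of one vertex. The notation $\Ot(\cdot)$ hides factors polylogarithmic in $n$.

A \emph{topological numbering} of a digraph is a map $\tau$ from vertices to integers such that $\tau(u)\le\tau(v)$ for every arc $uv$, and $\tau(u)=\tau(v)$ if and only if $u$ and $v$ are strongly connected.

\begin{definition}[\cite{KS24}]
For $A\subseteq V(H)$, let $R_H(A)$ be the set of vertices reachable from $A$ in $H$. The \emph{path net} $\Pi_H(A)$ consists of the vertices of $R_H(A)$ that can reach $A$ in $H$.
\end{definition}

The next lemma is the observation behind~\cite{KS24}, stated for an arbitrary subgraph.

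\begin{lemma}\label{l:net}
Let $H\subseteq G$, and let $B\subseteq V(H)$ contain every vertex of $H$ incident with an arc of $G$ that is not in $H$. Let $S$ be an SCC of $G$ that meets $V(H)$. If $S\cap B=\emptyset$, then $S$ is an SCC of $H$. Otherwise, $S\cap V(H)=\Pi_H(S\cap B)$.
\end{lemma}
\begin{proof}
If $S\cap B=\emptyset$, a path in $G[S]$ that starts in $H$ uses only arcs of $H$, which gives the first claim. Otherwise, $\Pi_H(S\cap B)\subseteq S$ is clear. For $v\in S\cap V(H)$, take a path from $v$ to $S\cap B$ in $G[S]$. Up to its first vertex in $B$, it is a path in $H$. Symmetrically, $v$ is reachable from $S\cap B$ in $H$.
\end{proof}

\paragraph{Topology trees.}
We use Frederickson's topology trees~\cite{Fre85,Fre97}. For each tree of a forest of maximum degree three, they give a hierarchy of vertex sets, called \emph{clusters}, of height $O(\log n)$. The leaves are the single vertices and the root is the whole tree. Every other cluster is the disjoint union of its one or two children. Each cluster is connected in the forest, and at most three forest edges leave it. The hierarchy is built in linear time. Inserting or deleting a forest edge takes $O(\log n)$ time and replaces $O(\log n)$ clusters.

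A minimum spanning forest of a graph of maximum degree three can be maintained in $O(\sqrt n)$ time per update, with $O(1)$ changes to the forest~\cite{Fre85}.

\paragraph{Planar graph toolbox.}
We need two dynamic planar graph algorithms.

\begin{lemma}\label{l:dec}
The SCCs of a planar digraph subject to arc deletions can be maintained explicitly, as vertex lists with their sizes, in $\Ot(n)$ total time. A topological numbering with constant-time access can be maintained within the same bound.
\end{lemma}
\begin{proof}
The first claim is the main result of~\cite{IKLS17}. The second is a standard addition. Give each SCC a subinterval of $[1,n]$ whose length is its size, in topological order, and let $\tau(v)$ be the left end of the interval of the SCC of $v$. When an SCC splits, scan the arcs incident with all its parts except a largest one. This finds every arc between different parts. Sort the parts topologically and divide the interval among them. A vertex is scanned only when the size of its SCC halves.
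\end{proof}

An embedding is given by the \emph{rotations}, that is, the cyclic orders of the edges around the vertices. A \emph{corner} is a pair of consecutive edges in a rotation. A \emph{flip} takes a closed curve that meets the drawing only in one or two vertices, detaches the part on one side of the curve, and reattaches it at the same vertices, possibly mirrored. An \emph{elementary operation} is a flip, an edge deletion, or an embedding-respecting edge insertion. Each is specified by $O(1)$ corners.

\begin{theorem}[\cite{HR20}, using~\cite{HR17}]\label{t:hr}
An embedding of an initially edgeless planar graph can be maintained deterministically under planarity-preserving edge insertions and deletions in $O(\log^3 n)$ amortized time. The embedding changes only by elementary operations, amortized $\Ot(1)$ of them per update. The predecessor and successor of an edge in a rotation can be found in $O(\log^2 n)$ time.
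\end{theorem}

\section{A worst-case data structure}\label{s:worst}

The bottleneck in~\cite{KS24} is a path net data structure that needs cubic preprocessing time and requires the query set to lie on $O(1)$ faces. Ours is built in near-linear time, accepts any query set, and tolerates arc failures. It is constructed in Section~\ref{s:net}.

\begin{theorem}\label{t:net}
Given an $n$-vertex planar digraph $G$, in $\Ot(n)$ time one can compute a family of nonempty \emph{canonical sets} of vertices, with every vertex in $\Ot(1)$ of them, and a data structure supporting the following.
\begin{enumerate}[label=(\arabic*),itemsep=0pt]
\item Given $A\subseteq V(G)$, $F\subseteq E(G)$, and constant-time access to a topological numbering of $G-F$, partition $\Pi_{G-F}(A)$, or $R_{G-F}(A)$, into canonical sets in $\Ot(|A|+|F|)$ time.
\item \emph{Register} a path net computed in (1), or unregister it later, within the same time.
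\item If the registered nets form a laminar family, then given $v$, find in $O(\log^2 n)$ time a registered net containing $v$, or report that there is none.
\end{enumerate}
\end{theorem}

We store the canonical sets as arrays. The output of (1) then gives the size of the net, and an iterator over it with constant delay.

We plug this into the framework of~\cite{KS24}, which rests on the following combination of dynamic $r$-divisions and reachability certificates.

\begin{theorem}[\cite{Sub93,KS98,CK22}; see {\cite[Sections 2 and 3]{KS24}}]\label{t:rdiv}
Let $r\in[1,n]$. Under planarity-preserving updates one can maintain a division $\rdiv$ of $G$ into $O(n/r)$ subgraphs (\emph{pieces}) of size $O(r)$, with the following data.
\begin{itemize}[itemsep=0pt]
\item For each piece $P$, a set $\partial P$ of $O(\sqrt r)$ vertices, including all those shared with other pieces.
\item For each piece, any auxiliary data structure that can be built in $T(r)$ time.
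\item A digraph $X$ of size $\Ot(n/\sqrt r)$ with the same reachability relation on $\partial\rdiv=\bigcup_P\partial P$ as $G$.
\end{itemize}
Preprocessing takes $\Ot(n+\frac nr T(r))$ time. An update takes $\Ot(r+T(r))$ worst-case time.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}(b)]
For each piece $P$ we store its SCCs, the size of the largest one, a topological numbering, and the data structure of Theorem~\ref{t:net}. We choose a representative vertex in each SCC of $P$ that avoids $\partial P$. For each canonical set we store the array of its vertices outside $\partial P$ and the number of representatives in it. Thus $T(r)=\Ot(r)$.

After an update we unregister all nets and compute the SCCs of $X$. This gives $S\cap\partial\rdiv$ for every SCC $S$ of $G$ that meets $\partial\rdiv$. By Lemma~\ref{l:net}, such an $S$ meets a piece $P$ only if it meets $\partial P$, and then $S\cap V(P)=\Pi_P(S\cap\partial P)$. We compute and register all these nets, with $F=\emptyset$. Within a piece they are disjoint, so the total time is $\Ot(\sum_P|\partial P|)=\Ot(n/\sqrt r)$. We obtain the size of each such $S$, and a partition of $S$ into $S\cap\partial\rdiv$ and nonempty stored arrays.

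The remaining SCCs of $G$ are exactly the SCCs of pieces that have a representative lying in no registered net. The stored counters give their number. Every SCC of a piece is contained in an SCC of $G$, so the largest SCC size is the maximum of the sizes just computed and those stored with the pieces.

A query about $v\in\partial\rdiv$ is a table lookup. Any other $v$ lies in a single piece $P$. Operation (3) either finds its net, and hence its SCC, or shows that its SCC is the one stored for $P$. The update time is $\Ot(r+n/\sqrt r)$, and we take $r=n^{2/3}$.
\end{proof}

\section{Dynamic strongly connected components}\label{s:sccs}

To get below $n^{2/3}$ we cannot visit all the pieces of an $r$-division. Instead, we apply Theorem~\ref{t:net} to the whole graph and treat recent deletions as failures. Recent insertions are handled by the following theorem, proved in Section~\ref{s:reach}.

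\begin{theorem}\label{t:reach}
Let $G$ be an initially edgeless planar digraph with a set $T$ of $O(\sqrt n)$ \emph{terminals}. There is a deterministic data structure that processes $t$ planarity-preserving arc updates and single-vertex changes of $T$ in $\Ot(n+t\sqrt n)$ time. Given a vertex $s$, it lists the terminals that can reach $s$ in $\Ot(\sqrt n)$ time.
\end{theorem}

By also running it on the reversed graph, we can list the terminals reachable from $s$, and hence those strongly connected with $s$.

These tools compute any one SCC in $\Ot(\sqrt n)$ time. However, one deletion may create many SCCs, and the next insertion may merge them again. To avoid paying for this repeatedly, we keep older versions of the graph and apply deletions to all of them, as Roditty and Zwick do~\cite{RZ16}. The versions are chosen by the logarithmic method~\cite{BS80}.

\paragraph{Phases and levels.}
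We work in phases of $K=\lceil\sqrt n\rceil$ updates and show that a phase costs $\Ot(n)$ amortized time. Let $G^0$ be the graph at the start of the phase, let $F$ be the set of its arcs deleted so far, and put $H=G^0-F$. Let $e_1,\dots,e_q$ be the arcs inserted so far, where a reinserted arc counts as new. Let $T$ be the set of their endpoints.

Fix $\ell=O(\log n)$ with $2^\ell>K$. For $0\le j\le\ell$, put $q_j=2^j\lfloor q/2^j\rfloor$, and let $H_j$ be $H$ together with those of $e_1,\dots,e_{q_j}$ that have not been deleted. Then
\[ G=H_0\supseteq H_1\supseteq\dots\supseteq H_\ell=H. \]
For $j<\ell$, \emph{batch $j$} consists of the arcs $e_i$ with $q_{j+1}<i\le q_j$, deleted or not. It has $0$ or $2^j$ arcs. An SCC of $H_j$ is \emph{marked at level $j$} if it contains the head of an arc of batch $j$.

An unmarked SCC of $H_j$ contains no arc of batch $j$, so it is an SCC of $H_{j+1}$. This has the following consequence.
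\begin{quote}
$(\ast)$ The SCC of $v$ in $G$ is the marked SCC containing $v$ at the smallest level at which one exists. If none exists, it is the SCC of $v$ in $H$.
\end{quote}
There are at most $K$ marked SCCs. They form a laminar family, because the graphs $H_j$ are nested.

\paragraph{The data structure.}
At the start of a phase we build the data structure of Theorem~\ref{t:net} for $G^0$ and start that of Lemma~\ref{l:dec} for $H$. We keep the sizes of the SCCs of $H$ in a heap. Each SCC of $H$ has a representative, and each canonical set has a counter of the representatives in it. When an SCC splits, every part without a representative receives one. This happens at most $n$ times, so all of the above costs $\Ot(n)$ per phase.

For each $j<\ell$ we run Theorem~\ref{t:reach} on $H_j$ and its reverse, with terminals $T$. These instances persist across phases. At the end of a phase we insert the missing arcs, so that every $H_j$ equals $G$, and we empty $T$. Each instance receives $O(K)$ updates per phase, and its graph is always planar.

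Each marked SCC $S$ at level $j$ has a \emph{record}, created from a terminal $z\in S$ as follows.
\begin{enumerate}[itemsep=0pt]
\item Find $A=S\cap T$ by querying $H_j$ from $z$. Give each vertex of $A$ a level-$j$ pointer to the record.
\item By Lemma~\ref{l:net}, $S=\Pi_H(A)$. Partition this net into canonical sets and register it.
\item Store $|S|$ and the number $c(S)$ of SCCs of $H$ contained in $S$, obtained by summing the counters.
\end{enumerate}
Since $|A|+|F|=O(K)$, creating or discarding a record takes $\Ot(\sqrt n)$ time. To \emph{complete} level $j$, we go through the heads of batch $j$ and create a record from each one that has no level-$j$ pointer.

\paragraph{Updates.}
Suppose $e_q$ is inserted, and let $2^j$ be the largest power of two dividing $q$. The graphs $H_0,\dots,H_j$ become equal to $G$, the batches below $j$ become empty, and batch $j$ changes from empty to nonempty. The higher levels are not affected. We discard the records below level $j$ and complete level $j$.

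Suppose an arc $xy$ is to be deleted. At each level we first query from $x$ and discard the record of the marked SCC containing $x$, if there is one. We then delete the arc from all the graphs and complete all the levels. A marked SCC $S$ with $x\notin S$ remains an SCC, and no SCC of $H$ inside it splits. Hence its record remains correct.

\begin{lemma}
Only $O(K\log n)$ records are created in a phase.
\end{lemma}
\begin{proof}
Consider a maximal period in which batch $j$ is nonempty, and suppose it contains $d$ deletions. At most $d$ level-$j$ records are discarded during the period, and at most $2^j$ exist at its end. So at most $2^j+d$ are created. There are at most $K/2^j$ such periods, and they are disjoint. Each level therefore contributes at most $2K$ records.
\end{proof}

\paragraph{Counting and accessing the components.}
After each update we compute, for every record $S$, the record $\operatorname{top}(S)$ of the SCC of $G$ that contains $S$. If $S$ is at level $j$, take a head $z\in S$ of batch $j$ and follow its pointer of smallest level. All the current records at levels up to $j$ were created when $z$ was already a terminal, so $(\ast)$ shows that this is correct. It takes $\Ot(K)$ time for all records together.

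By $(\ast)$, the SCCs of $G$ are the distinct top records and the SCCs of $H$ outside them. Their number is the number of SCCs of $H$ minus the sum of $c(S)-1$ over the distinct top records $S$. The largest SCC size is the maximum over the records and the heap.

Given $v$, we apply Theorem~\ref{t:net}(3). If it finds a record $S$, we return the size and the canonical sets of $\operatorname{top}(S)$. Otherwise we return the SCC of $v$ in $H$. This proves Theorem~\ref{t:main}(a).

\section{The path net data structure}\label{s:net}

In this section we prove Theorem~\ref{t:net}.

\subsection{Overview}

Following Thorup~\cite{Tho04}, we decompose the graph recursively into regions, each bordered by $O(1)$ directed paths. A query selects $\Ot(|A|+|F|)$ regions so that $A$ and $F$ affect only single triangles. The vertices reachable from $A$ form a suffix of each bordering path, and we find these suffixes by a search in topological order. Inside a region, the net is then described by $O(1)$ comparisons, that is, by orthogonal range queries. Thorup's decomposition was earlier combined with range searching in~\cite{GNP10}, for a different problem.

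\subsection{Regions and rails}

We may assume that $G$ is weakly connected. We use the layering of~\cite{Tho04}. Fix a vertex $v_0$ and let $V_0=R_G(\{v_0\})$. For odd $i$, let $V_i$ consist of the remaining vertices that can reach $V_{<i}$. For even $i>0$, let it consist of the remaining vertices reachable from $V_{<i}$.

Each $V_{\le i}$ is closed under successors or under predecessors, so every SCC lies in one layer. Moreover, a path whose lowest layer is $V_i$ lies in $V_i\cup V_{i+1}$. The searches that define the layers give a spanning tree rooted at $v_0$. Along any path of this tree towards the root, the layer index never increases, and the part inside each layer is a directed path in one of the two directions.

Let $G_i=G[V_{i-1}\cup V_i\cup V_{i+1}]$. These graphs have total size $O(n)$. Every path through a vertex of $V_i$ lies in $G_i$, so
\[ \Pi_{G-F}(A)\cap V_i=\Pi_{G_i-F}(A\cap V(G_i))\cap V_i, \]
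and likewise for $R$. Vertices of $G_i$ with equal topological numbers in $G-F$ are strongly connected in $G_i-F$. We therefore treat each $G_i$ separately and report only vertices of $V_i$. A query visits only those $G_i$ that meet $A$, and each element of $A\cup F$ occurs in at most three of them.

Fix $i$. Add to the underlying graph of $G_i$ a root, obtained by contracting $V_{<i-1}$, or adjacent to $v_0$ if that set is empty. The result is planar and inherits the spanning tree. Triangulate it, first adding a dummy leaf if it has only two vertices. None of the added edges carries an arc. The duals of the non-tree edges form a spanning tree of the faces with maximum degree three. We build its topology tree.

A cluster of faces defines a \emph{region} $D$, which consists of the vertices and arcs on these faces. A vertex of $D$ is \emph{interior} if all its incident faces are in the cluster, and is a \emph{border vertex} otherwise. A \emph{border edge} has exactly one incident face in the cluster. The regions have total size $O(|V(G_i)|\log n)$, and a vertex is interior in $O(\log n)$ of them.

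\begin{lemma}\label{l:rails}
The border vertices of a region $D$ are covered by $O(1)$ directed paths of $D$, called its \emph{rails}. Each rail is a single border vertex, or a vertical path of the spanning tree that lies in one layer and consists of border edges.
\end{lemma}
\begin{proof}
The border vertices are the endpoints of the border edges. Every vertex has an even number of border edges, and at most three border edges are non-tree edges. Hence the set of border edges is the sum modulo two of at most three fundamental cycles. Its tree edges form the sum of at most six root paths, which is a union of $O(1)$ vertical paths. Cut these at the root and wherever the layer changes. Finally, add the endpoints of the non-tree border edges as one-vertex rails.
\end{proof}

\subsection{Preprocessing}

Take a heavy path decomposition of the spanning tree~\cite{ST83}, and cut the heavy paths at the root and wherever the layer changes. The resulting parts are directed paths. Number the vertices so that each part receives consecutive numbers, increasing along its direction. Every rail is then a concatenation of $O(\log n)$ \emph{ranges} of consecutive numbers.

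Let $Q_1,\dots,Q_c$ be the rails of a region $D$. For $v\in V(D)$, let $\inn_j(v)$ be the last position on $Q_j$ from which $v$ is reachable in $D$, or $-\infty$ if there is none. Let $\out_j(v)$ be the first position on $Q_j$ reachable from $v$ in $D$, or $+\infty$. To compute all the values $\inn_j$ in linear time, search from the vertices of $Q_j$ in reverse order, never revisiting a vertex. The values $\out_j$ are computed symmetrically.

Map each interior vertex $v\in V_i$ of $D$ to the point $(\inn_j(v),\out_j(v))_{j\le c}$, and build a range tree~\cite{Ben80} on these points. The dimension is constant. Thus the range tree defines a family of subsets, with each point in $\Ot(1)$ of them, and partitions the points of any axis-parallel box into $\Ot(1)$ of these subsets in $\Ot(1)$ time. We also build a one-dimensional range tree on $V_i$, ordered by the numbering. The nonempty subsets of all these range trees are the canonical sets. The total preprocessing time is $\Ot(n)$.

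\subsection{Answering queries}

Restrict $A$ and $F$ to $G_i$, and put $k=|A|+|F|$. For each vertex of $A$, call one incident face \emph{dirty}. For each arc of $F$, call both incident faces dirty. Partition the faces into the single dirty faces and the maximal clusters with no dirty face. This gives a set $\mathcal D$ of $O(k\log n)$ regions. A dirty face is given its three corners as one-vertex rails. The other regions of $\mathcal D$ contain no arc of $F$.

Let $\Sigma$ be the set of border vertices of the regions in $\mathcal D$. Then $A\subseteq\Sigma$. An interior vertex belongs to only one region of $\mathcal D$, so $\Sigma\cap V(D)$ is exactly the border of $D$ for each $D\in\mathcal D$.

The rails of these regions consist of $\Ot(k)$ ranges. We partition $\Sigma$ into \emph{segments}. Each endpoint of a range is a segment by itself, and so is each maximal run of consecutive numbers in $\Sigma$ that contains no endpoint. Every segment is a path of $G_i-F$, and every rail is a concatenation of segments.

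There are $\Ot(k)$ pairs consisting of a range and a segment inside it. Indeed, if a segment is not an endpoint of a range containing it, then the edge following the segment lies on that range. This edge is a border edge of at most two regions of $\mathcal D$, and each has $O(1)$ rails. We list all the pairs after sorting the endpoints.

\begin{lemma}\label{l:search}
In $\Ot(k)$ time one can find, on every segment, the first vertex reachable from $A$ in $G_i-F$ and the last vertex that can reach $A$ in $G_i-F$.
\end{lemma}
\begin{proof}
By symmetry we consider only the first task. Let $\tau$ be the given numbering. It is nondecreasing along each segment. We keep a priority queue of vertices of $\Sigma$, keyed by $\tau$ and initialized with $A$.

Repeatedly extract a vertex $v$ of minimum key. If its segment $\sigma$ is already \emph{settled}, do nothing. Otherwise, find by binary search the first vertex $v'$ of $\sigma$ with $\tau(v')=\tau(v)$, and settle $\sigma$ at $v'$. Then, for every region $D\in\mathcal D$ and every rail $Q$ of $D$ containing $\sigma$, insert into the queue:
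\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item the first vertex of the segment that follows $\sigma$ on $Q$, if there is one;
\item for each rail $Q'$ of $D$, the first vertex of $Q'$ reachable from $v'$ in $D-F$, if there is one.
\end{enumerate}
The vertices in (ii) are given by the values $\out_j(v')$, or are found directly if $D$ is a dirty face. Each segment is settled at most once, so the search takes $\Ot(k)$ time.

Let $\Sigma'$ be the union of the suffixes of the settled segments that start at their vertices $v'$. As $v'$ is strongly connected with $v$, all of $\Sigma'$ is reachable from $A$. Every inserted vertex is reachable from the vertex being processed, so the extracted keys never decrease. Hence, if a vertex $z$ is ever in the queue, its segment gets settled at some $v'$ with $\tau(v')\le\tau(z)$. Since $v'$ is the first vertex of the segment with its number, $z\in\Sigma'$. In particular $A\subseteq\Sigma'$, and by (i), $\Sigma'$ meets each rail in a suffix.

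Suppose $u\in\Sigma'$ reaches $z\in\Sigma$ in $D-F$ for some $D\in\mathcal D$. The segment of $u$ lies on a rail of $D$, and it was settled at a vertex that reaches $u$ along this rail. Step (ii) then inserted a vertex no later than $z$ on a rail containing $z$. Thus $z\in\Sigma'$. Every path of $G_i-F$ between vertices of $\Sigma$ is a concatenation of such paths, so $\Sigma'$ contains all the vertices of $\Sigma$ reachable from $A$.
\end{proof}

On a segment in $V_i$, the net is the interval between the two vertices found, which may be empty. We partition it using the one-dimensional range tree.

Now consider a region $D\in\mathcal D$ that is not dirty. Let $f_j$ be the first position on $Q_j$ reachable from $A$, and $l_j$ the last position that can reach $A$. Both are known from Lemma~\ref{l:search}, and we use $f_j=+\infty$ and $l_j=-\infty$ if they do not exist. A path from $A$ to an interior vertex of $D$ stays in $D$ after its last border vertex, and symmetrically for paths to $A$. Hence an interior vertex $v$ is in the net if and only if
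\begin{equation}\label{e:box}
\inn_j(v)\ge f_j\ \text{ for some } j,\qquad\text{and}\qquad \out_{j'}(v)\le l_{j'}\ \text{ for some } j'.
\end{equation}
Grouping the vertices by the smallest such $j$ and $j'$ splits this condition into $O(1)$ disjoint boxes, which the range tree of $D$ partitions into canonical sets. Dirty faces have no interior vertices. For $R_{G-F}(A)$ we simply drop the conditions about reaching $A$. This proves part (1) of Theorem~\ref{t:net}.

\subsection{Locating a vertex}

We keep a static segment tree over the numbering of $V_i$, and one over the positions of each rail of each region. An interval is stored at $O(\log n)$ nodes of a tree, in heaps keyed by the size of the net it belongs to. Among the intervals that contain a given position, one with the largest net can then be found in $O(\log n)$ time.

To register a net, we store its intervals on the segments in $V_i$. For each non-dirty $D\in\mathcal D$, we also store the nonempty intervals $[f_j,l_j]$ at the rails of $D$, with a pointer to all the thresholds of~\eqref{e:box}. All the vertices of these intervals belong to the net. This takes $\Ot(k)$ time, as does unregistering.

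Given $v\in V_i$, we first look for a stored interval of the numbering that contains $v$. If there is none, we consider each region $D$ in which $v$ is interior, and each rail $Q_j$ of $D$. We take the largest net whose interval on $Q_j$ contains $\inn_j(v)$, and test~\eqref{e:box} for it. This test decides exactly whether $v$ is in that net. The total time is $O(\log^2 n)$.

Suppose $v$ belongs to a registered net $\Pi$ and was not found in the first step. Then $v$ is interior in some region $D$ used for $\Pi$, and $\inn_j(v)\ge f_j$ for some $j$. The vertex at position $\inn_j(v)$ reaches $v$, and so $\inn_j(v)\le l_j$. The net tested for this rail thus shares a vertex with $\Pi$ and is at least as large. By laminarity it contains $\Pi$, and the test succeeds. This completes the proof of Theorem~\ref{t:net}.

\section{The terminal reachability data structure}\label{s:reach}

In this section we prove Theorem~\ref{t:reach}.

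\subsection{Overview}

Like Diks and Sankowski~\cite{DS07}, we keep a hierarchy of subgraphs with boundaries of size $O(\sqrt n)$, and recompute a sparse description of each changed subgraph from those of its children. There are two new difficulties.

First, the hierarchy has to survive changes of the embedding. We use the topology tree of a spanning forest whose fundamental cuts are all small. This hierarchy does not depend on the embedding at all.

Second, the terminals may lie anywhere, whereas the known interval structure of planar reachability~\cite{Sub93,DS07,IKLS17} concerns vertices on a few faces. We show that, for arbitrary sources, the reachable parts of the boundary are still unions of few intervals of suitable lists, and that these lists can be computed by graph searches.

\subsection{Reducing to degree three}

When a vertex first takes part in an update, we attach three permanent pendant edges to it. Until then it is isolated and can be ignored. We maintain an embedding of the resulting undirected graph by Theorem~\ref{t:hr}.

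Let $\hG$ be obtained by replacing each original vertex $v$ with a cycle. The cycle has one vertex for each edge at $v$, in the order of the rotation. Cycle edges carry both arcs, original edges carry their arcs of $G$, and pendant edges carry none. We identify $v$ with the cycle vertex at its first pendant edge. The graph $\hG$ is plane, has $O(n)$ vertices and maximum degree three, and has the same reachability between original vertices as $G$. The rotation at any of its vertices can be found in $\Ot(1)$ time.

An elementary operation \emph{touches} the $O(1)$ vertices of $\hG$ that correspond to the edges at its corners, or to the inserted or deleted edge. Changing the arcs on an edge touches its endpoints, and changing a terminal touches that terminal. We call all of these \emph{steps}. There are amortized $\Ot(1)$ steps per update.

A step inserts or deletes only edges between touched vertices. In $\hG$, the curve of a flip crosses only cycle edges between touched vertices. Therefore:
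\begin{quote}
$(\ast\ast)$ If a connected vertex set of $\hG$ contains no touched vertex, then the step keeps its incident edges and arcs, and it either keeps all its rotations or reverses all of them.
\end{quote}

\subsection{A hierarchy with small boundaries}

After every $\lceil\sqrt n\rceil$ steps we rebuild everything except the embedding. At a rebuild, we split $V(\hG)$ recursively down to single vertices. By the planar separator theorem~\cite{LT79} and the degree bound, a set $N$ can be split into two parts of at most a constant fraction of its size, with $O(\sqrt{|N|})$ edges between them. An edge cut at depth $d$ of this recursion gets weight $-d$. Edges inserted after the rebuild are \emph{new} and get weight $1$.

We maintain a minimum spanning forest of $\hG$ and its topology trees. The \emph{boundary edges} of a cluster $C$ are the edges of $\hG$ with exactly one endpoint in $C$. The \emph{holes} of $C$ are the faces of the connected plane graph $\hG[C]$ that contain boundary edges.

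\begin{lemma}\label{l:cluster}
Every cluster has $O(\sqrt n)$ boundary edges and at most three holes.
\end{lemma}
\begin{proof}
Removing $C$ from its tree leaves at most three subtrees, and every boundary edge leads to one of them. Each subtree lies in a single face of $\hG[C]$, which bounds the number of holes. It remains to show that the fundamental cut of any forest edge $e$ has $O(\sqrt n)$ edges.

There are $O(\sqrt n)$ new edges in total. Let $f$ be an old edge of the cut, and let $N$ be the set whose split cut $f$. The forest path between the endpoints of $f$ contains $e$, and by minimality it has no edge heavier than $f$. Every edge leaving $N$ is heavier than $f$, so both endpoints of $e$ lie in $N$. The sets containing these endpoints form a chain with geometrically decreasing sizes. Their splits cut $O(\sqrt n)$ edges in total.
\end{proof}

Recursive bisection was used by Kolman~\cite{Kol25} to construct static spanning trees with small fundamental cuts. What matters here is that a minimum spanning forest keeps this property under updates.

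\subsection{The structure of exits}

Walking around a hole puts its boundary edges in a cyclic order. We draw a cluster $C$ on the sphere as $\hG[C]$ together with its boundary edges, cut short so that they end in this order on the rim of an empty disc inside their hole. We use one topological fact, a consequence of the Jordan curve theorem. If four points lie on the rim of a disc in the order $s,a,s',a'$, then an $s$--$s'$ curve and an $a$--$a'$ curve that avoid the interior of the disc must meet.

An \emph{exit} of $C$ is an arc with its tail in $C$ and its head outside $C$. For a hole $h$ of $C$ and $u\in C$, let $\Out_h(u)$ be the set of exits in $h$ whose tails are reachable from $u$ inside $C$. A \emph{gap} of a nonempty subset $Y$ of a cyclically ordered set is a maximal cyclic interval disjoint from $Y$.

\begin{lemma}\label{l:onegap}
Let $u,v\in C$ with $\Out_h(v)\ne\emptyset$. Then $\Out_h(u)\setminus\Out_h(v)$ is contained in one gap of $\Out_h(v)$.
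\end{lemma}
\begin{proof}
Otherwise there are exits $s,a,s',a'$ in this cyclic order, with $s,s'\in\Out_h(v)$ and $a,a'\in\Out_h(u)\setminus\Out_h(v)$. The paths from $u$ to $a$ and $a'$ contain no vertex reachable from $v$ inside $C$. So they are disjoint from the paths from $v$ to $s$ and $s'$, which is impossible.
\end{proof}

We need a similar statement for certain sets of exits of a child cluster. Call a set $X$ of exits in a hole $g$ of $C$ a \emph{block} if, for some $p\in C$, it consists of consecutive elements of $\Out_g(p)$.

Let $P$ be the parent of $C$, and let $h$ be a hole of $P$. Define $\Out_h(X)$ as the set of exits of $P$ in $h$ that are last arcs of paths which start with an arc of $X$ and have all vertices but the last in $P$. This includes the arcs of $X$ that are themselves exits of $P$ in $h$.

\begin{lemma}\label{l:fourgaps}
Let $X$ be a block of $C$ with $\Out_h(X)\neq\emptyset$, and let $u\in P$. Then $\Out_h(u)\setminus\Out_h(X)$ meets at most four gaps of $\Out_h(X)$.
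\end{lemma}
\begin{proof}
Let $p$ and $g$ be as in the definition of a block. We have $\Out_h(X)\subseteq\Out_h(p)$. By Lemma~\ref{l:onegap} applied to $P$, the set $\Out_h(u)\setminus\Out_h(p)$ lies in one gap of $\Out_h(X)$. It suffices to show that $\Out_h(p)\setminus\Out_h(X)$ meets at most three gaps.

Let $B$ be the set of vertices reachable from $p$ inside $C$, and let $\Theta$ be an out-tree spanning $B$ and rooted at $p$. For each $a\in\Out_h(p)\setminus\Out_h(X)$, fix a path from $p$ that stays in $P$ until it ends with the arc $a$. Let $y(a)$ be its last arc with tail in $B$, and let $\pi(a)$ be its suffix starting with $y(a)$. Then $y(a)$ is an exit of $C$, it is not in $X$, and $\pi(a)$ avoids $B$ after its first vertex. As $C$ has at most three holes, it is enough to prove that if $y=y(a)$ and $y'=y(a')$ lie in the same hole of $C$, then $a$ and $a'$ lie in the same gap.

Suppose not. Then there are $s,s'\in\Out_h(X)$ such that $s,a,s',a'$ occur in this cyclic order. Let $\rho$ and $\rho'$ be paths that start with arcs $x,x'\in X$ and end with $s$ and $s'$, respectively. Let $\Delta$ be a thin closed disc around the tree $\Theta$. Each of $x,x',y,y'$ crosses the rim of $\Delta$ exactly once.

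We claim that the crossing points of $x$ and $x'$ are joined by an arc $\gamma$ of the rim that avoids the crossing points of $y$ and $y'$. This is clear if $x=x'$ or $y=y'$. Otherwise, consider the drawing of $C$ alone. Join the ends of $x$ and $x'$ by a chord of the disc in $g$, and join the ends of $y$ and $y'$ by a chord of the disc in their hole. If the two holes differ, these chords are disjoint. If they coincide, the chords can be drawn disjoint, because $X$ is consecutive in $\Out_g(p)$ and $y,y'\in\Out_g(p)\setminus X$. We obtain disjoint $x$--$x'$ and $y$--$y'$ curves outside the interior of $\Delta$. So the two pairs do not alternate on its rim, which proves the claim.

Now return to the drawing of $P$. Let $\Lambda$ be the union of $\pi(a)$, $\pi(a')$, and the undirected path of $\Theta$ between the tails of $y$ and $y'$. It connects $a$ with $a'$. It meets the rim of $\Delta$ only on $y$ and $y'$, so it avoids $\gamma$.

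Every vertex of $\Lambda$ reaches the tail of $a$ or of $a'$ inside $P$. Since $a,a'\notin\Out_h(X)$, no vertex of $\rho$ or $\rho'$ after the first one lies on $\Lambda$. Also, $\Lambda$ does not use the edges of $x$ and $x'$, because $y$ and $y'$ are its only edges with exactly one endpoint in $B$. Hence $\gamma$, together with the parts of $\rho$ and $\rho'$ that start at the ends of $\gamma$, connects $s$ with $s'$ and avoids $\Lambda$. This contradicts the cyclic order $s,a,s',a'$.
\end{proof}

\subsection{Computing summaries}

A \emph{source} of a cluster $C$ is a vertex of $C$ that is a terminal or is incident with a boundary edge. By Lemma~\ref{l:cluster}, there are $O(\sqrt n)$ sources. A \emph{summary} of $C$ stores, for each hole $h$:
\begin{itemize}[itemsep=0pt]
\item the cyclic order of its boundary edges;
\item a family of disjoint blocks, called \emph{lists}, each ordered along the hole;
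\item for each source $u$, a representation of $\Out_h(u)$ as a union of $O(\log^2 n)$ intervals of lists.
\end{itemize}
It also stores the rotation at one degree-three vertex of $C$, if there is one. By $(\ast\ast)$, a summary stays valid up to mirroring until a vertex of $C$ is touched, and the stored rotation tells whether it has been mirrored. A cluster with no such vertex is a single pendant vertex and needs no orientation.

A summary defines a digraph $\Gamma(C)$. For each list, take a balanced binary tree whose leaves are its exits, directed away from the root. Add arcs from each source to $O(\log^3 n)$ tree nodes that cover its intervals. A source then reaches in $\Gamma(C)$ exactly the exits that it reaches inside $C$. Every tree node represents an interval of a list, which is again a block.

The summary of a single vertex is trivial, and a cluster with one child shares the summary of that child. The remaining case is the following lemma. Note that the bound on the number of intervals does not grow from one level to the next.

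\begin{lemma}\label{l:merge}
Let $P$ have children $C_1$ and $C_2$, and let $W$ be the set of their sources. Given their summaries, a summary of $P$ can be computed in $\Ot(|W|)$ time.
\end{lemma}
\begin{proof}
Bring both summaries to their current orientation. The holes of $P$ are found by face tracing: walk along the cyclic orders of the children, switching to the other child at each edge that joins them. This takes $O(|W|)$ time.

Let $\Gamma$ be the union of $\Gamma(C_1)$ and $\Gamma(C_2)$, with an additional arc from each exit to its head whenever that head is in $P$. Delete all nodes not reachable from $W$. The size of $\Gamma$ is $\Ot(|W|)$.

Fix a hole $h$ of $P$ and write $\Out$ for $\Out_h$. Number the exits in $h$ consecutively along the hole, and let $Z$ be the resulting interval of integers. In $\Gamma$, a vertex $u\in W$ reaches exactly the subset $\Out(u)$ of $Z$, and a tree node $X$ reaches exactly $\Out(X)$. We represent $\Out(u)$ for all $u\in W$, which includes the sources of $P$.

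\emph{The procedure.} A \emph{task} is a pair $(I,J)$ of disjoint intervals of $Z$, with $I$ before $J$. To \emph{open} an interval with at least two elements is to create the task formed by its two halves. Opening a one-element interval creates a \emph{finished} task, and opening an empty one does nothing. The current tasks are disjoint, and their exits are called \emph{active}. We maintain the following invariant.
\begin{quote}
For each $u\in W$, the active exits of $\Out(u)$ belong to a single task, and the other exits of $\Out(u)$ are covered by the intervals recorded for $u$.
\end{quote}
Say that $u$ \emph{straddles} $(I,J)$ if $\Out(u)$ meets both $I$ and $J$. In that case put
\[ \kappa(u)=\min(\Out(u)\cap I)+\max(\Out(u)\cap I). \]

We begin by opening $Z$ and proceed in rounds. In a round, each unfinished task $(I,J)$ is replaced as follows. If no vertex of $W$ straddles it, we open $I$ and $J$. Otherwise, we choose as the \emph{pivot} a straddling vertex $p$ with the median value of $\kappa$, and put $L=\Out(p)\cap(I\cup J)$. The sets $L\cap I$ and $L\cap J$ are blocks of $P$, and they become lists. For every $u$ we record $\Out(u)\cap L$.

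The rest of $I\cup J$ is divided into the gaps of $L$ in the cyclic order of $I\cup J$. The \emph{inner} gap lies between $\max(L\cap I)$ and $\min(L\cap J)$. The \emph{outer} gap consists of the elements before $\min L$ or after $\max L$. Each of these two gaps becomes a task, formed by its parts in $I$ and in $J$. Every other gap is a subinterval of $I$ or of $J$, and we open it.

By Lemma~\ref{l:onegap}, the remaining active exits of $\Out(u)$ lie in one gap of $L$, so the invariant is preserved. By the same lemma with $u$ and $p$ exchanged, $\Out(u)\cap L$ is a cyclic interval of $L$. Thus $u$ receives $O(1)$ intervals per round. When all the tasks are finished, each $\Out(u)$ has at most one active exit. We turn the active exits into one-element lists and record them.

\emph{The number of rounds.} Suppose $u$ straddles the task made from the inner gap. Then $u$ straddled $(I,J)$, and $\Out(u)\cap I$ is contained in the union of $L$ and the inner gap. So its minimum is at least $\min(L\cap I)$, and its maximum exceeds $\max(L\cap I)$. Hence $\kappa(u)>\kappa(p)$. Similarly, $\kappa(u)<\kappa(p)$ if $u$ straddles the task made from the outer gap.

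Each of these two tasks therefore has at most half as many straddling vertices as $(I,J)$. Within $O(\log n)$ rounds after an interval is opened, each of its exits has been listed, or lies in a newly opened interval contained in one of its halves. So there are $O(\log^2 n)$ rounds.

\emph{Implementing a round.} All tasks are processed together. For any set of exits, the smallest and largest one reachable from each node of $\Gamma$ can be found in linear time, by processing the SCCs of $\Gamma$ in reverse topological order. Do this for the union of the sets $I$, and for the union of the sets $J$. By the invariant, this reveals the task of each $u$, whether $u$ straddles it, and the value $\kappa(u)$. One search from all the pivots then finds all the sets $L$, since a pivot reaches no active exit outside its own task.

It remains to compute the sets $\Out(u)\cap L$. Concatenate the sets $L$ of this round into one sequence. Every node of $\Gamma$ is reachable from some $u\in W$, so it reaches elements of at most one set $L$. These elements form at most two intervals of the sequence if the node is in $W$. If it is a tree node $X$, apply Lemma~\ref{l:fourgaps} with the pivot of $L$ in the role of $u$. It shows that $\Out(X)\cap L$ consists of at most four cyclic intervals of $L$, and hence at most five intervals of the sequence.

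We process the SCCs of $\Gamma$ in reverse topological order once more. For each SCC, we sort and merge the intervals of its out-neighbours and the elements of the sequence that it contains. The result always has $O(1)$ intervals. So a round takes $\Ot(|W|)$ time, and the lemma follows since $P$ has at most three holes.
\end{proof}

\subsection{Updates and queries}

A rebuild computes all the summaries bottom-up. The clusters have total size $O(n\log n)$, so by Lemma~\ref{l:merge} this takes $\Ot(n)$ time. That is $\Ot(\sqrt n)$ per step.

A step causes $O(1)$ updates of the minimum spanning forest. We then recompute, bottom-up, the summaries of the replaced clusters and of the clusters that contain a touched vertex. There are $O(\log n)$ of them, and each takes $\Ot(\sqrt n)$ time by Lemmas~\ref{l:cluster} and~\ref{l:merge}. All other summaries remain valid by $(\ast\ast)$. Hence $t$ updates take $\Ot(n+t\sqrt n)$ time.

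To answer a query about $s$, take the siblings of the clusters that contain $s$. There are $O(\log n)$ of them, and together with $\{s\}$ they partition the connected component of $s$. Form the union of their graphs $\Gamma(C)$ and the vertex $s$, and add an arc from each exit to its head. Every such head is $s$ or a source of one of these clusters.

A simple path from a terminal to $s$ splits into parts, each of which starts at a source of one of these clusters and ends with an exit of that cluster. Conversely, every connection in $\Gamma(C)$ corresponds to a real path. So a terminal reaches $s$ in $G$ if and only if it does so in the union. One backward search, in $\Ot(\sqrt n)$ time, finds all such terminals. This completes the proof of Theorem~\ref{t:reach}.

\section{Fully dynamic reachability and \#SSR}\label{s:ssr}

\begin{proof}[Proof of Theorem~\ref{t:ssr}]
For the amortized bound, use the data structure of Section~\ref{s:sccs}. Given $s$, let $A$ consist of $s$ and the terminals reachable from $s$ in $G=H_0$. A path from $s$ uses only arcs of $H$ after its last vertex in $A$, so $R_G(\{s\})=R_H(A)$. Theorem~\ref{t:net} partitions this set into canonical sets in $\Ot(\sqrt n)$ time. We add up their sizes to count the reachable vertices. To decide whether $s$ reaches $v$, we check whether one of them contains $v$.

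For the worst-case bound, use the data structure of Section~\ref{s:worst}. Given $s$, search from $s$ in the union of $X$ and a piece containing $s$. This finds the vertices of $\partial\rdiv$ reachable from $s$. For each piece $P$, let $A_P$ consist of those in $\partial P$, together with $s$ if $s\in V(P)$. The vertices of $P$ reachable from $s$ are exactly $R_P(A_P)$, and we partition this set by Theorem~\ref{t:net}. Counting $\partial\rdiv$ separately, we answer either kind of query in $\Ot(r+n/\sqrt r)=\Ot(n^{2/3})$ time.
\end{proof}

\end{document}
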